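\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fS}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
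\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Strichartz and resolvent estimates on closed hyperbolic manifolds]{Failure of lossless Strichartz and uniform resolvent estimates on closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed hyperbolic manifold of dimension $n\geqslant 3$ arising from the orthogonal group of a lattice over a totally real field. Every closed arithmetic hyperbolic manifold of even dimension $n\geqslant4$ is of this kind. We prove that the endpoint Strichartz estimate for the Schr\"odinger equation on $Y$ cannot hold without loss on a unit time interval, and that the Kenig--Ruiz--Sogge resolvent estimate on $Y$ is not uniform in the region $|\im\zeta|\geqslant 1$. The second statement gives a negative answer, for negatively curved manifolds, to a question of Dos Santos Ferreira, Kenig and Salo. When $n$ is even, both estimates fail by more than any power of the logarithm of the frequency.
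\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta\leqslant 0$ be the Laplacian of a complete Riemannian manifold $Y$ of dimension $n\geqslant 3$, and put $2^*=2n/(n-2)$ and $2_*=2n/(n+2)$. Two basic expressions of dispersion on $Y$ are the endpoint Strichartz estimate
\begin{equation}\label{str}
\|e^{it\Delta}f\|_{L^2([0,1],L^{2^*}(Y))}\ll\|f\|_2
\end{equation}
and the uniform resolvent estimate
\begin{equation}\label{res}
\|(\Delta+\zeta)^{-1}\|_{L^{2_*}(Y)\to L^{2^*}(Y)}\ll 1,\qquad |\im\zeta|\geqslant 1.
\end{equation}
On $\R^n$ these are theorems of Keel--Tao \cite{KT} and Kenig--Ruiz--Sogge \cite{KRS}. Both hold on hyperbolic space \cite{AP,HuS}. Lossless Strichartz estimates also survive a good deal of hyperbolic trapping: they hold on convex cocompact hyperbolic manifolds with a small limit set \cite{BGH}, and on all convex cocompact hyperbolic surfaces of infinite area \cite{HSTZ}.

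Much less is known when $Y$ is closed. For data of frequency at most $\lambda$, Burq, G\'erard and Tzvetkov \cite{BGT} proved \eqref{str} with an extra factor $\lambda^{1/2}$, which is sharp on the sphere. Dos Santos Ferreira, Kenig and Salo \cite{DKS} proved the bound in \eqref{res} outside a parabolic neighbourhood of the positive real axis, and asked whether the parabola may be replaced by a horizontal strip; see also \cite[(1.5)]{BSSY}. Bourgain, Shao, Sogge and Yao \cite{BSSY} showed that clustering of eigenvalues is an obstruction to this, and that the answer is negative on Zoll manifolds.

These counterexamples come from periodicity of the geodesic flow. Negative curvature is the opposite situation, and there the known results go in the positive direction. If $Y$ is closed and nonpositively curved, the region for the resolvent estimate can be enlarged by a logarithmic factor \cite[Theorem 1.4]{BSSY}. Moreover, Huang and Sogge \cite{HS}, building on their work with Blair \cite{BHS}, reduced the loss in \eqref{str} to $(\lambda/\log\lambda)^{1/2}$; see \cite{HQ} for the inhomogeneous version. The proofs stop at the Ehrenfest time, and leave open whether negative curvature is in fact enough for \eqref{str} and \eqref{res} to hold as stated. To our knowledge, neither estimate has been proved or disproved on any closed negatively curved manifold.

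We show that both estimates fail on closed manifolds of constant curvature $-1$, in every dimension $n\geqslant 3$.

\subsection{Statement of results}\label{sec:statement}

Let $F$ be a totally real number field with ring of integers $\cO$, and let $v_0$ be a real place of $F$. Let $(V,Q)$ be an anisotropic quadratic space of dimension $n+1$ over $F$ which has signature $(n,1)$ at $v_0$ and is positive definite at the other real places. We identify $\HH^n$ with the set of negative lines in $V_{v_0}$. If $L\subset V$ is an $\cO$-lattice, its orthogonal group $\OO(L)$ acts properly and cocompactly on $\HH^n$, with kernel $\{\pm1\}$. We call a closed hyperbolic manifold \emph{standard} if it is the quotient of $\HH^n$ by a torsion-free subgroup of finite index in some $\OO(L)/\{\pm1\}$.

For $c>0$ and large $\lambda$, put
\[
\cE_c(\lambda)=
\begin{cases}
\exp\Big(c\sqrt{\dfrac{\log\lambda}{\log\log\lambda}}\,\Big)&\text{if $n$ is even},\\[2ex]
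(\log\log\lambda)^c&\text{if $n$ is odd}.
\end{cases}
\]

\begin{theorem}\label{thm1}
Let $Y$ be a standard closed hyperbolic manifold of dimension $n\geqslant 3$. There are $c,C>0$ such that the following hold for all sufficiently large $\lambda$.
\begin{enumerate}
\item There is a nonzero $f\in L^2(Y)$, with spectrum in $[\lambda/C,\lambda]$ for $\sqrt{-\Delta}$, such that for all $s>0$,
\[
\|e^{it\Delta}f\|_{L^2([0,s],L^{2^*}(Y))}\geqslant s^{1/2}\,\cE_c(\lambda)\,\|f\|_2 .
\]
\item There is $\lambda'\in[\lambda/C,\lambda]$ such that for all $\sigma>0$,
\[
\|(\Delta+\lambda'^2+i\sigma)^{-1}\|_{L^{2_*}(Y)\to L^{2^*}(Y)}\geqslant\sigma^{-1}\cE_c(\lambda).
\]
\end{enumerate}
In particular, \eqref{str} and \eqref{res} are both false on $Y$.
\end{theorem}

\subsection{Remarks on the main theorem}

If $n$ is even, every closed arithmetic hyperbolic $n$-manifold is standard. If $n$ is odd, every closed arithmetic hyperbolic manifold of simplest type has a standard finite cover. See \cite{VS} and \cite[\S4]{ERT} for these facts, and note that a subgroup of $\OO(V)$ commensurable with $\OO(L)$ preserves a lattice.

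For even $n$, the theorem shows that \eqref{str} is not restored by allowing a loss of $(\log\lambda)^A$, or by shortening the time interval to $(\log\lambda)^{-A}$, for any $A$. Likewise, \eqref{res} remains false in the region $|\im\zeta|\geqslant(\log(2+|\zeta|))^A$.

The losses we obtain are $\lambda^{o(1)}$. Theorem \ref{thm1} therefore does not decide whether \eqref{str} and \eqref{res} hold with a loss of $\lambda^\epsilon$. It also says nothing about non-endpoint Strichartz estimates, or about non-arithmetic manifolds.

\subsection{Eigenfunctions above the critical size}

The obstruction behind Theorem \ref{thm1} is a single eigenfunction, rather than a cluster of eigenvalues. An eigenfunction of frequency $\lambda$ satisfies $\|\psi\|_{2^*}\gg\lambda^{-(n-2)/2}\|\psi\|_\infty$, so it is enough to find normalized eigenfunctions whose sup norms exceed $\lambda^{(n-2)/2}$ by an unbounded factor.

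\begin{theorem}\label{thm2}
Let $Y$ be as in Theorem \ref{thm1}. There are $c,C>0$ such that, for every sufficiently large $\lambda$, there are $\lambda'\in[\lambda/C,\lambda]$ and $\psi\in C^\infty(Y)$ with
\[
(\Delta+\lambda'^2)\psi=0,\qquad\|\psi\|_2=1,\qquad\|\psi\|_\infty\geqslant\lambda^{(n-2)/2}\cE_c(\lambda).
\]
\end{theorem}

The known lower bounds stop at this threshold. Rudnick and Sarnak \cite{RS} found arithmetic $3$-manifolds with $\|\psi\|_\infty\gg\lambda^{1/2}$, and Mili\'cevi\'c \cite{Mi2} obtained the same exponent for a wider class of $3$-manifolds. For $n\geqslant5$, Donnelly \cite{Do} obtained the exponent $(n-4)/2$. Brumley and Marshall proved power growth on a large class of locally symmetric spaces \cite{BM1}, and later reached the exponent $(n-2)/2$ for odd $n$, with a logarithmic loss \cite{BM2}. All of these bounds are compatible with \eqref{str} and \eqref{res}.

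The factor $\cE_c(\lambda)$ has the same shape as the lower bounds known on arithmetic surfaces, which are due to Iwaniec--Sarnak \cite{IS} and Mili\'cevi\'c \cite{Mi1}.

\subsection{A concrete example}

Take $F=\Q(\sqrt2)$, $L=\cO^{n+1}$, and
\[
Q(x)=x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2 .
\]
The elements of $\OO(L)$ that are congruent to the identity modulo $3$ form a torsion-free group. The quotient of $\HH^n$ by this group is standard, so Theorem \ref{thm1} gives a counterexample for each $n\geqslant3$.

\subsection{The method of proof}

Let $P(\psi)$ be a weighted sum of the values of $\psi$ at the points defined by the vectors in $L$ of a fixed length. The sum of $|P(\psi)|^2$ over an eigenbasis up to frequency $T$ has size $T^n$. Rudnick and Sarnak \cite{RS} observed that $P(\psi)$ is a Fourier coefficient of the theta lift of $\psi$ to $\SL_2$. In a suitable basis, only $O(T^2)$ of the terms are therefore nonzero, and this explains the exponent $(n-2)/2$.

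To pass this exponent, we apply the resonance method of Soundararajan \cite{So} inside the sparse family on which $P$ does not vanish. The scheme of comparing an amplified sum of periods with an amplified count of eigenfunctions is that of Mili\'cevi\'c \cite{Mi1,Mi2} and Brumley--Marshall \cite{BM1}. In those papers both sums are taken on the same group. Here the first is taken on $\OO(V)$ and the second on the double cover of $\SL_2$, and the two amplifiers are matched by the Eichler commutation relation. Each sum is estimated to within a constant factor, which matters because the gain is very small for odd $n$.

A prime of norm $q$ contributes a gain governed by a quantity $\beta_\p$, which has size $q^{-1/2}$ for even $n$ and $q^{-1}$ for odd $n$. This accounts for the two cases in the definition of $\cE_c$.

Section \ref{sec:notation} sets up the Hecke operators. Section \ref{sec:compare} states three estimates and deduces the theorems from them. The estimates are proved in Sections \ref{sec:amp}, \ref{sec:rel} and \ref{sec:trace}.

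\section{Notation and Hecke operators}\label{sec:notation}

We fix $F$, $V$ and $L$ as in Section \ref{sec:statement}, and put $d=[F:\Q]$, $N=n+1$ and $\Gamma=\OO(L)$. The manifold $Y$ is a finite cover of the compact orbifold $Y_0=\Gamma\backslash\HH^n$. Integrals over $Y_0$ are taken over a fundamental domain for $\Gamma/\{\pm1\}$. Implied constants may depend on these data and on the choices fixed in this section.

We write $\langle\cdot,\cdot\rangle$ for the bilinear form on $V$ with $\langle x,x\rangle=Q(x)$, and $q_{\fl}$ for the norm of an ideal $\fl$. When a prime $\p$ is understood, we put $q=q_\p$. The adeles and finite adeles of $F$ are denoted $\A$ and $\A_f$, and $\widehat M$ is the closure of a lattice $M$ in $V(\A_f)$.

\subsection{Radial functions and periods}

For $\lambda\geqslant0$, let $\varphi_\lambda$ be the radial solution of $(\Delta+\lambda^2)\varphi_\lambda=0$ on $\HH^n$ with $\varphi_\lambda(0)=1$. It satisfies $|\varphi_\lambda|\leqslant1$. For an integrable radial function $k$, put $\widehat k(\lambda)=\int_{\HH^n}k\varphi_\lambda$. Any bounded solution of $(\Delta+\lambda^2)\psi=0$ has the mean value property
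\begin{equation}\label{mean}
\int_{\HH^n}k(\dist(z,z_0))\psi(z)\,dz=\widehat k(\lambda)\psi(z_0).
\end{equation}

Fix $m\in Q(L)$ that is negative at $v_0$, and let $\Omega=\{x\in V:Q(x)=m\}$. Each $x\in\Omega$ spans a line $[x]\in\HH^n$, and
\begin{equation}\label{cosh}
\cosh^2\dist([x],[x'])=\langle x,x'\rangle^2/m^2\qquad\text{at }v_0 .
\end{equation}
The stabilizer $\Gamma_x$ is finite, and we put $w_x=2/|\Gamma_x|$. The intersection of $\Omega$ with a $\Gamma$-stable lattice consists of finitely many orbits, because its image in $\HH^n$ is locally finite and $Y_0$ is compact. The period we shall study is
\[
P(\psi)=\sum_{x\in\Gamma\backslash(\Omega\cap L)}w_x\,\psi([x]).
\]

If $u$ is a $\Gamma$-invariant function on $\Omega$ supported on finitely many orbits, we put
\[
\mu(u)=\sum_{x\in\Gamma\backslash\Omega}w_xu(x),\qquad
\Psi_{u,k}(z)=\sum_{x\in\Omega}u(x)\,k(\dist(z,[x])).
\]
Let $\psi$ be an eigenfunction on $Y_0$ of frequency $\lambda$. Unfolding and \eqref{mean} give
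\begin{equation}\label{unfold}
\int_{Y_0}\Psi_{u,k}=\mu(u)\int_{\HH^n}k,\qquad
\int_{Y_0}\Psi_{\one_L,k}\,\psi=\widehat k(\lambda)P(\psi).
\end{equation}

\subsection{A set of primes}

Let $S$ be a finite set of finite places containing those above $2$, those ramified over $\Q$, those where $m$ is not a unit, and those where $L$ is not self-dual. Choose an ideal $\mathfrak f$, divisible by each prime in $S$, such that every element of $1+\mathfrak f$ is a square in $F_w$ for all $w\in S$.

Let $\cP$ be the set of prime ideals $\p=(\varpi)$ with $\varpi\in1+\mathfrak f$ negative at $v_0$ and positive at the other real places. This is the set of primes in one narrow ray class modulo $\mathfrak f$, and it is disjoint from $S$. The prime ideal theorem for ray classes gives $\kappa>0$ with
\begin{equation}\label{pnt}
\#\{\p\in\cP:q_\p\leqslant x\}\sim\kappa\,x/\log x .
\end{equation}

\subsection{Neighbouring lattices}\label{sec:neighbours}

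Let $\cL=\OO(V)\cdot L$ be the class of $L$, and let $M\in\cL$ and $\p=(\varpi)\in\cP$. A \emph{$\p$-neighbour} of $M$ is a lattice $M'$ that agrees with $M$ away from $\p$, is self-dual at $\p$, and satisfies $[M:M\cap M']=q$. This is a symmetric relation. We recall the following elementary facts about Kneser's construction \cite{Kn}.
\begin{enumerate}
\item[(N1)] Sending $M'$ to the image of $\p M'$ in $M/\p M$ is a bijection from the neighbours of $M$ to the isotropic lines in $M/\p M$. A vector of $M_\p$ lies in $M'_\p$ if and only if its reduction is orthogonal to this line.
\item[(N2)] Every neighbour lies in $\p^{-1}M$. A vector $x\in\p^{-1}M_\p\setminus M_\p$ lies in $M'_\p$ for exactly one neighbour $M'$ if $Q(x)\in\cO_\p$, and for none otherwise.
\item[(N3)] We have $M'_\p=hM_\p$, where $h$ acts by $\mathrm{diag}(\varpi,\varpi^{-1})$ on a hyperbolic plane and trivially on its orthogonal complement.
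\end{enumerate}

\begin{lemma}\label{class}
If $\p\in\cP$, every $\p$-neighbour of a lattice in $\cL$ belongs to $\cL$.
\end{lemma}

\begin{proof}
It suffices to consider a neighbour $L'$ of $L$. For each finite place $w$ there is $h_w\in\SO(V_w)$ of spinor norm $\varpi$ with $h_wL_w=L'_w$. At $\p$ this follows from (N3). At $w\in S$ we may take $h_w=1$, since $\varpi$ is a square there. At the remaining places $\varpi$ is a unit, and every unit is the spinor norm of an element of $\SO(L_w)$ \cite[92:5]{OM}.

The spinor norms of $\SO(V)$ are the elements of $F^\times$ that are positive wherever $V$ is definite \cite[101:8]{OM}. Hence some $\gamma\in\SO(V)$ has spinor norm $\varpi$. Each $\gamma^{-1}h_w$ then has trivial spinor norm, so $L'$ is in the spinor genus of $L$. For an indefinite space of dimension at least $3$, the spinor genus is equal to the class \cite[104:5]{OM}.
\end{proof}

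\subsection{Hecke operators}\label{sec:hecke}

We identify a function $\psi$ on $Y_0$ with the $\OO(V)$-invariant function on $\HH^n\times\cL$ given by $\psi(gz,gL)=\psi(z)$. For $\p\in\cP$, Lemma \ref{class} allows us to define
\[
T_\p\psi(z,M)=\sum_{M'}\psi(z,M'),
\]
where $M'$ runs over the $\p$-neighbours of $M$. These operators commute with each other and with $\Delta$. They are self-adjoint on $L^2(Y_0)$ because the neighbour relation is symmetric.

Let $D_\p$ be the number of isotropic lines in $L/\p L$, and put $c_\p=1-(D_\p-1)/q$. We define an operator $U_\p$, and a function $u_\p$ on $V_\p$, by
\[
U_\p=q^{1-N/2}(T_\p+c_\p),\qquad
u_\p=q^{1-N/2}\Big(\sum_{L'}\one_{L'_\p}+c_\p\one_{L_\p}\Big),
\]
where $L'$ runs over the $\p$-neighbours of $L$. The normalization is explained by Lemma \ref{eichler}.

The letters $\fl,\fk,\fe$ will denote squarefree products of primes in $\cP$. We put $U_\fl=\prod_{\p\mid\fl}U_\p$, and let $u_\fl$ be the function on $V(\A_f)$ whose factors are $u_\p$ for $\p\mid\fl$ and $\one_{L_w}$ at the other places. As a function of $(z,M)$, the sum $\Psi_{\one_M,k}(z)$ is $\OO(V)$-invariant. It follows that
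\begin{equation}\label{hecke-psi}
U_\fl\Psi_{\one_L,k}=\Psi_{u_\fl,k}.
\end{equation}

Let $D'_\p$ be the number of isotropic lines in $L/\p L$ orthogonal to a vector $x$ with $Q(x)\equiv m$. By Witt's theorem this does not depend on $x$. Define
\[
\alpha_\p=q^{2-N}(D_\p-D'_\p),\qquad\beta_\p=q^{1-N/2}(D'_\p+c_\p),
\]
and extend $\alpha$ and $\beta$ multiplicatively. By (N1) and (N2), we have the following identities on $\Omega$:
\begin{equation}\label{u-omega}
\sum_{L'}\one_{L'_\p}=D'_\p\one_{L_\p}+\one_{\p^{-1}L_\p\setminus L_\p},\qquad
u_\p=\beta_\p\one_{L_\p}+q^{1-N/2}\one_{\p^{-1}L_\p\setminus L_\p}.
\end{equation}

\begin{lemma}\label{local}
For each $\p\in\cP$ there is $\epsilon=\pm1$ such that
\[
(\alpha_\p,\beta_\p)=
\begin{cases}
\big(1-\epsilon q^{-n/2},\ \epsilon q^{-1/2}+q^{(1-n)/2}\big)&\text{if $n$ is even},\\
\big(1+\epsilon q^{(1-n)/2},\ -\epsilon q^{-1}+q^{(1-n)/2}\big)&\text{if $n$ is odd}.
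\end{cases}
\]
If $n=3$, then $\epsilon=-1$.
\end{lemma}

\begin{proof}
A nondegenerate quadratic space of odd dimension $r$ over $\mathbb F_q$ has $(q^{r-1}-1)/(q-1)$ isotropic lines. If $r$ is even one must add $\epsilon q^{r/2-1}$, where $\epsilon=1$ if the space is split and $\epsilon=-1$ otherwise. The formulae follow on taking $r=n+1$ and $r=n$.

Let $n=3$, and let $\delta$ be the determinant of $V$. It is negative at $v_0$ and has even valuation outside $S$, and $\epsilon$ is the Hilbert symbol $(\delta,\varpi)_\p$. By the definition of $\cP$, we have $(\delta,\varpi)_{v_0}=-1$ and $(\delta,\varpi)_w=1$ for $w\neq v_0,\p$. Hilbert reciprocity gives $\epsilon=-1$.
\end{proof}

\subsection{Eigenfunctions and amplifiers}

The space $L^2(Y_0)$ is the orthogonal sum of the joint eigenspaces of $\Delta$ and the $T_\p$ for $\p\in\cP$, which are finite dimensional. In each of them we choose a real orthonormal basis with at most one member outside the kernel of $P$. This gives a basis $\{\psi_j\}$ with $(\Delta+\lambda_j^2)\psi_j=0$. We put
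\[
\cD=\{j:\lambda_j>0,\ P(\psi_j)\neq0\}.
\]
Distinct elements of $\cD$ have distinct systems of eigenvalues.

An \emph{amplifier of length $X$} is an operator $R=\sum_\fl a_\fl U_\fl$ with real coefficients that vanish for $q_\fl>X$. We write $R\psi_j=R_j\psi_j$, and attach to $R$ the two quadratic forms
\[
\cQ_0(R)=\sum_\fl a_\fl^2\prod_{\p\mid\fl}(1+q_\p^{-1}),\qquad
\cQ_1(R)=\sum_\fk\alpha_\fk\Big(\sum_{(\fe,\fk)=1}a_{\fk\fe}\beta_\fe\Big)^2 .
\]

\section{A comparison of amplified sums}\label{sec:compare}

\subsection{The three estimates}

The first estimate counts the eigenfunctions with nonzero period.

\begin{prop}\label{trace}
If $T$ is sufficiently large and $R$ is an amplifier of length $T^{1/(10d)}$, then
\[
\sum_{j\in\cD,\ \lambda_j\leqslant T}R_j^2\ll T^2\cQ_0(R).
\]
\end{prop}

The second bounds their periods from below on average.

\begin{prop}\label{relative}
There is $C_0>1$ such that, if $T$ is sufficiently large and $R$ is an amplifier of length $T^{1/(10d)}$, then
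\[
\sum_{T/C_0\leqslant\lambda_j\leqslant C_0T}R_j^2P(\psi_j)^2\gg T^n\cQ_1(R).
\]
\end{prop}

In both propositions, the implied constant and the threshold for $T$ are independent of $R$. The third estimate says that the two quadratic forms are not comparable.

\begin{prop}\label{amplifier}
There is $c>0$ such that, for all sufficiently large $X$, there is an amplifier $R$ of length $X$ with $\cQ_1(R)\geqslant\cE_c(X)\cQ_0(R)>0$.
\end{prop}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Let $\lambda$ be large. Put $T=\lambda/C_0$ and $X=T^{1/(10d)}$, and take $R$ from Proposition \ref{amplifier}. Only indices in $\cD$ contribute to the sum in Proposition \ref{relative}. We compare this sum with the one in Proposition \ref{trace}, the latter taken with $\lambda$ in place of $T$. This gives $j$ with $\lambda/C_0^2\leqslant\lambda_j\leqslant\lambda$ and
\[
P(\psi_j)^2\gg\lambda^{n-2}\cE_c(X).
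\]
As $P$ is a fixed finite combination of point evaluations, $\|\psi_j\|_\infty^2$ satisfies the same bound. Let $\psi$ be the normalized pullback of $\psi_j$ to $Y$. Since $\log X\asymp\log\lambda$, Theorem \ref{thm2} follows after decreasing $c$.

Put $\lambda'=\lambda_j$. The radial differential equation and the bound $|\varphi_{\lambda'}|\leqslant1$ give $|\varphi_{\lambda'}'(r)|\leqslant\lambda'^2r$. Hence $\varphi_{\lambda'}(r)\geqslant1/2$ for $r\leqslant1/\lambda'$. We apply \eqref{mean} with $k$ the characteristic function of the ball of radius $1/\lambda'$, and $z_0$ a point where $|\psi|$ is maximal. H\"older's inequality gives
\[
\lambda^{-n}\|\psi\|_\infty\ll\lambda^{-n+n/2^*}\|\psi\|_{2^*}.
\]
As $n/2^*=(n-2)/2$, we obtain $\|\psi\|_{2^*}\gg\cE_c(\lambda)$. On the other hand,
\[
|e^{it\Delta}\psi|=|\psi|,\qquad(\Delta+\lambda'^2+i\sigma)^{-1}\psi=(i\sigma)^{-1}\psi,\qquad\|\psi\|_{2_*}\ll\|\psi\|_2=1 .
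\]
Both parts of Theorem \ref{thm1} follow after decreasing $c$ once more.\qed

\section{The choice of amplifier}\label{sec:amp}

In this section we prove Proposition \ref{amplifier}. By Lemma \ref{local}, there is $q_0$ such that all $\p\in\cP$ with $q\geqslant q_0$ satisfy
\begin{equation}\label{ab}
1-q^{-1}\leqslant\alpha_\p\leqslant2,\qquad\frac{2}{3q}\leqslant|\beta_\p|\leqslant1 .
\end{equation}
For even $n$ we also have $|\beta_\p|\asymp q^{-1/2}$.

\subsection{Truncating a product}

\begin{lemma}\label{truncate}
Let $\cP_0\subset\cP$ be a finite set of primes of norm at least $q_0$. For $\p\in\cP_0$, let $a_\p$ be a real number of the same sign as $\beta_\p$ with $|a_\p|\leqslant1/2$. Suppose that
\begin{equation}\label{budget}
\sum_{\p\in\cP_0}(a_\p^2+a_\p\beta_\p)\log q_\p\leqslant\tfrac14\log X .
\end{equation}
Put $a_\fl=\prod_{\p\mid\fl}a_\p$ if $\fl$ is composed of primes in $\cP_0$ and $q_\fl\leqslant X$, and $a_\fl=0$ otherwise. Then the corresponding amplifier satisfies
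\[
\frac{\cQ_1(R)}{\cQ_0(R)}\geqslant\frac12\prod_{\p\in\cP_0}\Big(1+\frac{a_\p\beta_\p}{3}\Big).
\]
\end{lemma}

\begin{proof}
Consider the triples $(\fk,\fe,\fe')$ composed of primes in $\cP_0$ with $(\fk,\fe\fe')=1$. We give such a triple the nonnegative weight
\[
\prod_{\p\mid\fk}a_\p^2\alpha_\p\prod_{\p\mid\fe}a_\p\beta_\p\prod_{\p\mid\fe'}a_\p\beta_\p .
\]
The total weight is $W=\prod_{\p\in\cP_0}\big((1+a_\p\beta_\p)^2+a_\p^2\alpha_\p\big)$, and $\cQ_1(R)$ is the weight of the triples with $q_{\fk\fe}\leqslant X$ and $q_{\fk\fe'}\leqslant X$. The weighted mean of $\log(q_\fk q_\fe q_{\fe'})$ is
\[
\sum_{\p\in\cP_0}\frac{a_\p^2\alpha_\p+2a_\p\beta_\p(1+a_\p\beta_\p)}{(1+a_\p\beta_\p)^2+a_\p^2\alpha_\p}\log q_\p\leqslant\tfrac12\log X
\]
by \eqref{ab} and \eqref{budget}. Markov's inequality therefore gives $\cQ_1(R)\geqslant W/2$.

We also have $1\leqslant\cQ_0(R)\leqslant\prod_{\p\in\cP_0}\big(1+a_\p^2(1+q_\p^{-1})\big)$. It remains to compare the local factors. Dropping the subscript $\p$ and using \eqref{ab}, we find
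\[
\frac{(1+a\beta)^2+a^2\alpha}{1+a^2(1+q^{-1})}-1
\geqslant\frac{2a\beta-2a^2q^{-1}}{1+a^2(1+q^{-1})}
\geqslant\frac{|a|(2|\beta|-q^{-1})}{3/2}\geqslant\frac{a\beta}{3}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{amplifier}}

Let $c_1>0$ be a small constant. All sums over primes below are estimated using \eqref{pnt} and partial summation.

If $n$ is odd, we take $\cP_0=\{\p\in\cP:q_0\leqslant q_\p\leqslant c_1\log X\}$ and $|a_\p|=1/2$. The left side of \eqref{budget} is $O(c_1\log X)$, so \eqref{budget} holds if $c_1$ is small enough. Moreover,
\[
\sum_{\p\in\cP_0}a_\p\beta_\p\gg\sum_{\p\in\cP_0}q_\p^{-1}\gg\log\log\log X .
\]

If $n$ is even, we use the coefficients of \cite{So}. Put $\Lambda=c_1\sqrt{\log X\log\log X}$, and take
\[
\cP_0=\{\p\in\cP:\Lambda^2\leqslant q_\p\leqslant\Lambda^4\},\qquad|a_\p|=\frac{\Lambda}{\sqrt{q_\p}\,\log q_\p}.
\]
For large $X$ we have $|a_\p|\leqslant1/2$. The left side of \eqref{budget} is $\ll\Lambda^2/\log\Lambda+\Lambda\ll c_1^2\log X$, so \eqref{budget} again holds for small $c_1$. In this case
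\[
\sum_{\p\in\cP_0}a_\p\beta_\p\gg\sum_{\p\in\cP_0}\frac{\Lambda}{q_\p\log q_\p}\gg\frac{\Lambda}{\log\Lambda}\gg\sqrt{\frac{\log X}{\log\log X}} .
\]
In both cases the proposition follows from Lemma \ref{truncate}.\qed

\section{The amplified sum of periods}\label{sec:rel}

In this section we prove Proposition \ref{relative}. We put $X=T^{1/(10d)}$ and $u=\sum_\fl a_\fl u_\fl$. We regard $u$ as a function on $\Omega$, where it is even and $\Gamma$-invariant.

\subsection{Separation of rational points}

The following use of the product formula is the same as in \cite[Lemma 5.1]{BM1}.

\begin{lemma}\label{separation}
If $x,x'\in\Omega$ lie in the support of $u$ and $x'\neq\pm x$, then $\dist([x],[x'])\gg X^{-2}$.
\end{lemma}

\begin{proof}
We have $x\in\fl^{-1}L$ and $x'\in\fl'^{-1}L$ with $q_\fl,q_{\fl'}\leqslant X$. Put $\xi=\langle x,x'\rangle^2-m^2$. By \eqref{cosh}, its value at $v_0$ is $m^2\sinh^2\dist([x],[x'])$, which is nonzero. As $\xi$ lies in $(\fl\fl')^{-2}$ times a fixed fractional ideal, its norm has absolute value $\gg X^{-4}$. At the other real places, $|\xi|\leqslant m^2$ by the Cauchy--Schwarz inequality. Hence $|\xi|_{v_0}\gg X^{-4}$.
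\end{proof}

\subsection{The diagonal contribution}

\begin{lemma}\label{diagonal}
We have $\mu(u^2)=\mu(\one_L)\,\cQ_1(R)$, and $\mu(\one_L)>0$.
\end{lemma}

\begin{proof}
The second assertion holds because $\Omega\cap L$ is nonempty. Let $\Omega_\fk$ be the set of $x\in\Omega\cap\fk^{-1}L$ with $x\notin L_\p$ for all $\p\mid\fk$. These sets are disjoint, and \eqref{u-omega} gives
\begin{equation}\label{u-expand}
u=\sum_\fk q_\fk^{1-N/2}\Big(\sum_{(\fe,\fk)=1}a_{\fk\fe}\beta_\fe\Big)\one_{\Omega_\fk}.
\end{equation}
It also gives $\prod_{\p\mid\fk}(T_\p-D'_\p)\Psi_{\one_L,k}=\Psi_{\one_{\Omega_\fk},k}$ for any $k$. We integrate this identity over $Y_0$. Since $T_\p$ is self-adjoint and $T_\p1=D_\p$, we obtain from \eqref{unfold} that
\[
\mu(\one_{\Omega_\fk})=\mu(\one_L)\prod_{\p\mid\fk}(D_\p-D'_\p)=\mu(\one_L)\,q_\fk^{N-2}\alpha_\fk .
\]
The lemma follows on squaring \eqref{u-expand} and applying $\mu$.
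\end{proof}

\subsection{Proof of Proposition \ref{relative}}

Fix a nonzero real function $k_0\in C_c^\infty((1/2,1))$, and put $k(r)=k_0(Tr)$ and $\Psi=\Psi_{u,k}$. Rescaling the metric by $T$ and comparing with Euclidean space shows that, for large $T$,
\[
\|k\|_{L^1(\HH^n)}\ll T^{-n},\qquad\|\Delta^ik\|^2_{L^2(\HH^n)}\asymp T^{4i-n}\quad(i=0,1,2).
\]
By Lemma \ref{separation}, the terms of $\Psi$ attached to distinct pairs $\pm x$ have disjoint supports once $T$ is large. Thus $(\Delta^i\Psi)^2=2\Psi_{u^2,(\Delta^ik)^2}$. Let $b_j=\int_{Y_0}\Psi\psi_j$. Then Parseval's identity, \eqref{unfold} and Lemma \ref{diagonal} give
\[
\sum_j\lambda_j^{4i}b_j^2=\|\Delta^i\Psi\|_2^2\asymp T^{4i-n}\cQ_1(R)\qquad(i=0,1,2).
\]
The cases $i=0$ and $i=2$ show that the terms with $\lambda_j\notin[T/C_0,C_0T]$ contribute $O(C_0^{-4}T^{4-n}\cQ_1(R))$ to the sum with $i=1$. If $C_0$ is a sufficiently large constant, it follows that
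\[
\sum_{T/C_0\leqslant\lambda_j\leqslant C_0T}b_j^2\gg T^{-n}\cQ_1(R).
\]
Finally, \eqref{hecke-psi} and \eqref{unfold} give $b_j=R_j\widehat k(\lambda_j)P(\psi_j)$, and $|\widehat k(\lambda_j)|\leqslant\|k\|_1\ll T^{-n}$. This proves the proposition.\qed

\section{The amplified count of theta lifts}\label{sec:trace}

In this section we prove Proposition \ref{trace}. We lift the $\psi_j$ with $j\in\cD$ to an orthogonal family of cusp forms on the double cover of $\SL_2$, and apply Bessel's inequality there.

\subsection{The Weil representation}

Let $G=\SL_2$ and $[G]=G(F)\backslash G(\A)$, and put
\[
\mathsf n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\mathsf t(s)=\begin{pmatrix}s&0\\0&s^{-1}\end{pmatrix}.
\]
Let $\mathbf e$ be the standard character of $F\backslash\A$, which is $e^{2\pi ix}$ at the real places and has conductor $\cO_\p$ for $\p\notin S$. Let $\widetilde G(\A)$ be the metaplectic double cover, which splits canonically over $G(F)$ and over $\mathsf n(\A)$. We use the following standard properties of the Weil representation $\omega$ of $\widetilde G(\A)$ on the Schwartz space of $V(\A)$, and of its local factors; see \cite{We,Ge}.
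\begin{enumerate}
\item[(W1)] The representation $\omega$ is unitary and commutes with the linear action of the orthogonal group. The nontrivial element of the kernel of the covering acts by $(-1)^N$.
\item[(W2)] We have $\omega(\mathsf n(b))\phi(x)=\mathbf e(bQ(x))\phi(x)$. Up to scalars of modulus one, a lift of $\mathsf t(s)$ sends $\phi(x)$ to $|s|^{N/2}\phi(sx)$, and a lift of the Weyl element acts by the Fourier transform for the pairing $\mathbf e(2\langle x,x'\rangle)$.
\item[(W3)] For $\p\notin S$, the cover splits over $K_\p=G(\cO_\p)$, compatibly with the splitting over $\mathsf n(\cO_\p)$. The group $K_\p$ fixes the characteristic function of every self-dual lattice in $V_\p$.
\item[(W4)] For every $\phi$, the function $g\mapsto\sum_{x\in V}\omega(g)\phi(x)$ is left invariant under $G(F)$ and has moderate growth.
\end{enumerate}
In all representations considered below, the kernel of the covering acts as in (W1). We choose the Haar measure on $G(\A)$ so that $K_\p$ has volume one for $\p\notin S$.

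\subsection{The Eichler commutation relation}

Let $\p=(\varpi)\in\cP$, put $t=\mathsf t(\varpi)$, and choose a lift $\tilde t$ of $t$. By (W2),
\[
\omega(\tilde t)\one_{L_\p}=\varepsilon\,q^{-N/2}\one_{\p^{-1}L_\p}\qquad\text{with }|\varepsilon|=1 .
\]
Let $\pi$ be a unitary representation of the local metaplectic group, and let $v$ be a $K_\p$-fixed vector. The group $K'_\p=K_\p\cap tK_\p t^{-1}$, which has index $q^2+q$ in $K_\p$, acts on $\pi(\tilde t)v$ through a character that does not depend on $\pi$ or $v$. This character is trivial, because $\omega(\tilde t)\one_{L_\p}$ is not orthogonal to $\one_{L_\p}$. We may therefore define an operator on $K_\p$-fixed vectors by
\begin{equation}\label{tau}
\tau_\p v=\overline\varepsilon\,q^{-1}\sum_{k\in K_\p/K'_\p}\pi(k\tilde t)v=\overline\varepsilon\,(q+1)\int_{K_\p}\pi(k\tilde t)v\,dk .
\end{equation}
As $t^{-1}\in K_\p tK_\p$, the adjoint of $\tau_\p$ is a scalar multiple of $\tau_\p$. In particular $\tau_\p$ is normal.

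The next lemma is a form of the Eichler commutation relation; see \cite{Ra} for the general theory. We include a proof because we need the exact constants.

\begin{lemma}\label{eichler}
In the Weil representation, $\tau_\p\one_{L_\p}=u_\p$.
\end{lemma}

\begin{proof}
The double coset $K_\p tK_\p$ is the disjoint union of the $q^2$ cosets $\mathsf n(b)tK_\p$ with $b\in\cO/\p^2$, the $q-1$ cosets $\mathsf n(b/\varpi)K_\p$ with $b\in(\cO/\p)^\times$, and $t^{-1}K_\p$. By (W2), the cosets of the last two kinds contribute functions supported in $L_\p$ to $\tau_\p\one_{L_\p}$. Those of the first kind contribute
\[
q^{-1-N/2}\,\one_{\p^{-1}L_\p}(x)\sum_{b\in\cO/\p^2}\mathbf e_\p(bQ(x))=q^{1-N/2}\,\one_{\p^{-1}L_\p}(x)\,\one_{\cO_\p}(Q(x)).
\]
By (N2), the difference $h=\tau_\p\one_{L_\p}-u_\p$ is therefore supported in $L_\p$. It is fixed by $K_\p$, so its Fourier transform is also supported in $L_\p$. As $L_\p$ is self-dual, $h$ is a multiple of $\one_{L_\p}$.

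Give $L_\p$ volume one. By \eqref{tau}, the inner product of $\tau_\p\one_{L_\p}$ with $\one_{L_\p}$ is $(q+1)q^{-N/2}$. That of $u_\p$ with $\one_{L_\p}$ is $q^{1-N/2}(D_\p/q+c_\p)$. These are equal by the definition of $c_\p$, so $h=0$.
\end{proof}

\subsection{The theta lift}

For $z\in\HH^n$, let $Q_z$ be the positive definite form on $V_{v_0}$ obtained by changing the sign of $Q$ on the line $z$ and keeping it on $z^\perp$. Let $\phi_z$ be the product of $e^{-2\pi Q_z}$ at $v_0$ and $e^{-2\pi Q}$ at the other real places. For $M\in\cL$ and $\psi\in C^\infty(Y_0)$, put
\[
\theta(g,z,M)=\sum_{x\in V}\omega(g)(\phi_z\otimes\one_{\widehat M})(x),\qquad
\theta\psi(g)=\int_{Y_0}\theta(g,z,L)\psi(z)\,dz .
\]
The kernel is $\OO(V)$-invariant as a function of $(z,M)$. All the functions $\theta\psi$ are fixed by one compact open subgroup $K_S\prod_{\p\notin S}K_\p$ over which the cover splits. They also transform by one fixed character under the preimage of $\SO(2)$ at each real place, since the Gaussians $\phi_z$ do.

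\begin{lemma}\label{lift}
The functions $\theta\psi_j$ with $j\in\cD$ are nonzero, pairwise orthogonal cusp forms. Put $f_j=\theta\psi_j/\|\theta\psi_j\|_2$. Then the following hold.
\begin{enumerate}
\item[(a)] For $\p\in\cP$, the form $f_j$ is an eigenfunction of $\tau_\p$, and its eigenvalue is that of $U_\p$ on $\psi_j$.
\item[(b)] If $v$ is real and $Z\in\mathfrak{sl}_2(F_v)$, then $\|Zf_j\|_2\ll(1+\lambda_j)\|Z\|$ for $v=v_0$, and $\|Zf_j\|_2\ll\|Z\|$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the Casimir operator, as in \cite{Sh}. At a real place, let $\mathsf h,\mathsf e_+,\mathsf e_-$ be the usual basis of $\mathfrak{sl}_2$. These elements act in the Weil representation by $E+N/2$, $2\pi iQ$ and $i\,\square/(8\pi)$, where $E$ is the Euler operator and $\square$ is the Laplacian of the form $Q$. Hence $\mathcal C=\mathsf h^2-2\mathsf h+4\mathsf e_+\mathsf e_-$ acts by
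\[
\big(E(E+N-2)-Q\,\square\big)+N(N-4)/4 .
\]
The operator in parentheses is the Casimir operator of the orthogonal group. At $v\neq v_0$ it annihilates $\phi_z$. At $v_0$ it acts on $\phi_z(x)$ as the Laplacian in $z$ does, because $\phi_{hz}(hx)=\phi_z(x)$ for $h\in\OO(V_{v_0})$. Thus $\theta\psi_j$ is an eigenfunction of $\mathcal C$, with eigenvalue $N(N-4)/4-\lambda_j^2$ at $v_0$ and $N(N-4)/4$ elsewhere. In particular it is an automorphic form.

As $V$ is anisotropic, the constant term of $\theta(g,z,L)$ is $\omega(g)(\phi_z\otimes\one_{\widehat L})(0)$. This is independent of $z$ by (W1). Since $\int_{Y_0}\psi_j=0$, the form $\theta\psi_j$ is cuspidal. It and its derivatives therefore decay rapidly \cite[I.2]{MW}.

For $x\in\Omega$ we have $Q_z(x)=|m|_{v_0}\cosh(2\dist(z,[x]))$. We evaluate the $m$-th Fourier coefficient of $\theta\psi_j$ at a lift of $\mathsf t(\sqrt y)\in G(F_{v_0})$. By (W2) and \eqref{unfold}, it is a nonzero multiple of
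\[
\widehat{k_y}(\lambda_j)P(\psi_j),\qquad\text{where }k_y(r)=\exp(-2\pi y|m|_{v_0}\cosh2r).
\]
As $y\to\infty$, we have $\widehat{k_y}(\lambda_j)/\int k_y\to\varphi_{\lambda_j}(0)=1$. Hence $\theta\psi_j\neq0$ for $j\in\cD$.

By Lemma \ref{eichler}, applying $\tau_\p$ to $\theta(g,z,L)$ in the variable $g$ has the same effect as applying $U_\p$ in the variable $z$. As $U_\p$ is self-adjoint, we obtain $\tau_\p\theta\psi=\theta U_\p\psi$, which proves (a). Distinct elements of $\cD$ are now separated by an eigenvalue of the symmetric operator $\mathcal C$ at $v_0$, or of one of the normal operators $\tau_\p$. This gives the orthogonality.

Finally, we have $\mathcal C=\mathsf h^2+(\mathsf e_++\mathsf e_-)^2-(\mathsf e_+-\mathsf e_-)^2$, and $\mathsf e_+-\mathsf e_-$ acts on $f_j$ by a fixed scalar. Integration by parts gives
\[
\|\mathsf hf_j\|_2^2+\|(\mathsf e_++\mathsf e_-)f_j\|_2^2=-\int_{[G]}\mathcal Cf_j\cdot\overline{f_j}+O(1),
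\]
which proves (b).
\end{proof}

\subsection{Truncating the cusp}\label{sec:cusp}

Let $B\subset G$ be the upper triangular subgroup. We write $g\in G(\A)$ as $\mathsf n(b)\mathsf t(s)k$, with $k$ in the standard maximal compact subgroup, and put $y(g)=|s|^{2/d}$. Each class in $B(F)\backslash G(\A)$ has a representative
\begin{equation}\label{coords}
g=\mathsf n(b)\,\mathsf t(\sqrt y\,s_0)\,k .
\end{equation}
Here $y=y(g)$ is embedded diagonally at the real places, while $b\in\A$ and the norm one idele $s_0$ range over fixed relatively compact fundamental domains. In these coordinates, the measure is a constant multiple of $y^{-d-1}\,db\,dy\,ds_0\,dk$.

Let $\fS(y_1,y_2)$ be the set of representatives \eqref{coords} with $y_1\leqslant y<y_2$. By reduction theory \cite[I.2]{MW}, there is $y_0>0$ such that $\fS(y_0,\infty)$ maps onto $[G]$, and $\fS(y_1,\infty)$ maps injectively to $[G]$ if $y_1$ is large. We put $\fS=\fS(y_0,T^2)$.

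\begin{lemma}\label{cusp}
If $T$ is large, $j\in\cD$ and $\lambda_j\leqslant T$, then $\int_{\fS(T^2,\infty)}|f_j|^2\ll T^{-2}$.
\end{lemma}

\begin{proof}
Fix a lift $h$ of $\mathsf t(\sqrt y\,s_0)k$. The function $b\mapsto f_j(\mathsf n(b)h)$ on $F\backslash\A$ has mean zero. It is invariant under a fixed compact open subgroup of $\A_f$, because the finite part of $h$ lies in a fixed compact set. We may therefore regard it as a function on a fixed real torus of dimension $d$. Its derivative in the coordinate $b_v$ is $(Zf_j)(\mathsf n(b)h)$, where $Z=\mathrm{Ad}(h_v^{-1})\mathsf e_+$ has norm $O(1/y)$.

We apply the Poincar\'e inequality on this torus and integrate over the remaining coordinates. As $\fS(T^2,\infty)$ injects into $[G]$, the integral in the lemma is $\ll T^{-4}\sum_Z\|Zf_j\|_2^2$, where $Z$ runs over a fixed basis of $\prod_{v\mid\infty}\mathfrak{sl}_2(F_v)$. The result now follows from Lemma \ref{lift}(b).
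\end{proof}

\subsection{The test function}

Let $\eta>0$ be small. Let $\mathcal Z$ be the set of $Z=(Z_v)_{v\mid\infty}$ such that each $Z_v\in\mathfrak{sl}_2(\R)$ is symmetric, $\|Z_{v_0}\|\leqslant\eta/T$, and $\|Z_v\|\leqslant\eta$ for $v\neq v_0$. Let $\rho f(g)$ be the mean of $f(g\exp Z)$ over $Z\in\mathcal Z$.

By Lemma \ref{lift}(b), we may fix $\eta$ so that $\|\rho f_j-f_j\|_2\leqslant1/4$ for all $j\in\cD$ with $\lambda_j\leqslant T$. By Lemma \ref{cusp}, the norm of such an $f_j$ on the image of $\fS$ in $[G]$ is at least $3/4$ when $T$ is large. Hence
\begin{equation}\label{mass}
\int_\fS|\rho f_j|^2\geqslant1/4 .
\end{equation}

Put $\tau_\fl=\prod_{\p\mid\fl}\tau_\p$. Lemma \ref{lift}(a) gives $\sum_\fl a_\fl\tau_\fl f_j=R_jf_j$. Using \eqref{tau} and the transformation law of $f_j$ under the compact subgroups, we may write
\begin{equation}\label{Phi}
R_j\,\rho f_j(g)=\int_{G(\A)}f_j(gh)\Phi(h)\,dh .
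\end{equation}
Here $\Phi$ is a function on $\widetilde G(\A)$ that does not depend on $j$, and both $|\Phi|$ and the integrand descend to $G(\A)$. The support $\cB$ of $|\Phi|$ is contained in the disjoint union, over $q_\fl\leqslant T^{1/(10d)}$, of the sets
\[
\cB_\fl=\exp(\mathcal Z)\SO(2)^d\times K_S\times\prod_{\p\mid\fl}K_\p\mathsf t(\varpi_\p)K_\p\times\prod_{\p\notin S,\ \p\nmid\fl}K_\p ,
\]
where $\varpi_\p$ is the chosen generator of $\p$. On $\cB_\fl$ we have $|\Phi|\ll T^2|a_\fl|/q_\fl$, and $\cB_\fl$ has volume $\ll T^{-2}\prod_{\p\mid\fl}(q_\p^2+q_\p)$. It follows that
\begin{equation}\label{Phi-norm}
\|\Phi\|_2^2\ll T^2\cQ_0(R).
\end{equation}

\subsection{Bounding the non-central contributions}

For $g\in G(\A)$, let $\cN(g)$ be the number of $\gamma\in G(F)$ with $g^{-1}\gamma g\in\cB\cB^{-1}$.

\begin{lemma}\label{count}
If $T$ is large, then $\int_\fS\cN(g)\,dg\ll1$.
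\end{lemma}

\begin{proof}
Put $X=T^{1/(10d)}$. Let $g\in\fS$ be as in \eqref{coords}, and let $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)$ be counted by $\cN(g)$. The element $\mathsf t(\sqrt y)^{-1}g$ lies in a fixed compact set. At the finite places, this implies that the entries of $\gamma$ lie in $r^{-1}\cO$ for some positive integer $r\ll X^2$. At every real place, it implies that
\begin{equation}\label{entries}
\gamma_1,\gamma_3,\gamma_4\ll1,\qquad\gamma_2\ll y .
\end{equation}

Let $z=g_{v_0}i$ in the upper half plane, so that $\re z=b_{v_0}$ and $\im z\asymp y$. The element $\gamma$ moves $z$ a distance $O(1/T)$. Therefore, at the place $v_0$,
\begin{equation}\label{move}
\frac{|\gamma_3z^2+(\gamma_4-\gamma_1)z-\gamma_2|}{\im z}=2\sinh\frac{\dist(\gamma z,z)}2\ll\frac1T .
\end{equation}
Taking the imaginary part of the polynomial in $z$ gives
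\begin{equation}\label{imag}
|2\gamma_3b_{v_0}+\gamma_4-\gamma_1|_{v_0}\ll1/T .
\end{equation}
The elements $\gamma=\pm1$ contribute $O(1)$ to the integral. For the others, we fix $r$ and distinguish two cases. In both we use the fact that the norm of a nonzero element of $r^{-1}\cO$ has absolute value at least $r^{-d}$.

Suppose that $\gamma_3\neq0$. Then $\gamma$ is determined by $\gamma_1,\gamma_3,\gamma_4$. By \eqref{entries} it lies in a set of $O(r^{3d})$ matrices that does not depend on $g$. We have $|\gamma_3|_{v_0}\gg r^{-d}$, so for each such matrix \eqref{imag} confines $b_{v_0}$ to an interval of length $O(r^d/T)$. This case contributes $O(r^{4d}/T)$.

Suppose that $\gamma_3=0$. If $\gamma_1\neq\gamma_4$, then $|\gamma_4-\gamma_1|_{v_0}\gg r^{-d}\gg T^{-1/5}$, which contradicts \eqref{imag} for large $T$. Hence $\gamma_1=\gamma_4=\pm1$ and $\gamma_2\neq0$, and \eqref{move} gives $|\gamma_2|_{v_0}\ll y/T$. The elements of $r^{-1}\cO$ that are $O(y)$ at all real places, including $0$, are separated by $\gg r^{-d}y^{1-d}$ at $v_0$. There are therefore $O(r^dy^d/T)$ nonzero choices of $\gamma_2$. This case contributes
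\[
\ll\frac{r^d}{T}\int_{y_0}^{T^2}\frac{dy}{y}\ll\frac{r^d\log T}{T}.
\]

Summing over $r\ll X^2$, we find that the integral is $\ll1+X^{8d+2}/T+X^{2d+2}(\log T)/T\ll1$.
\end{proof}

\subsection{Proof of Proposition \ref{trace}}

By \eqref{Phi}, the value $R_j\,\rho f_j(g)$ is the integral over $[G]$ of $f_j(h)$ against the kernel $\mathcal K(g,h)=\sum_{\gamma\in G(F)}\Phi(g^{-1}\gamma h)$. Unfolding and the Cauchy--Schwarz inequality give
\[
\int_{[G]}|\mathcal K(g,h)|^2\,dh\leqslant\sum_{\gamma\in G(F)}\int_{G(\A)}|\Phi(g^{-1}\gamma gh)\Phi(h)|\,dh\leqslant\cN(g)\|\Phi\|_2^2 .
\]
The $f_j$ are orthonormal by Lemma \ref{lift}, so Bessel's inequality implies
\[
\sum_{j\in\cD,\ \lambda_j\leqslant T}R_j^2\,|\rho f_j(g)|^2\leqslant\cN(g)\|\Phi\|_2^2 .
\]
We integrate this over $\fS$, and apply \eqref{mass}, \eqref{Phi-norm} and Lemma \ref{count}. This gives Proposition \ref{trace}, and completes the proof of Theorems \ref{thm1} and \ref{thm2}.\qed

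\end{document}
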